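\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\bd}{\partial_\infty\Gamma}
\newcommand{\ob}{\mathrm{b}}
\DeclareMathOperator{\PO}{PO}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\RH}{RH}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{maintheo}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}

\title{Obstructions for Anosov representations into $\PO(p,q)$\\
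and for compact quotients of $\HH^{4,2}$ and $\HH^{8,6}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p>q\geq 2$, and let $P_k<\PO(p,q)$ be the stabilizer of an isotropic $k$-plane. Li recently proved that a group with a $\{P_1,P_q\}$-Anosov representation into $\PO(p,q)$ has virtual cohomological dimension less than $p$. We show that for $p=q+1$ the $P_q$-Anosov condition alone gives this bound. It follows that the pseudo-Riemannian hyperbolic spaces $\HH^{4,2}$ and $\HH^{8,6}$ have no compact quotients. This settles the smallest open case of Kobayashi's space form conjecture and disproves a conjecture of Kobayashi--Yoshino and Kassel--Morita--Tholozan. For general $p>q$, we show that $P_1$ can be replaced in Li's theorem by $P_{q-1}$ and, outside five signatures, by any $P_k$ with $k<q$.
\end{abstract}

\section{Introduction}

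Anosov representations, defined by Labourie \cite{Lab} and extended to all word hyperbolic groups by Guichard--Wienhard \cite{GW}, are the higher rank counterpart of convex cocompact representations; see \cite{KLP,GGKW,BPS} for their main characterizations. Once a Lie group $G$ and a parabolic subgroup $P$ are fixed, one would like to know how large a group with a $P$-Anosov representation into $G$ can be. Restrictions of this kind are studied in \cite{CT,KiTr,ER,Li}, among other places.

We consider $G=\PO(p,q)$ with $p>q\geq2$, and write $P_k$ for the stabilizer of an isotropic $k$-plane of $\R^{p,q}$. A group $\Gamma$ with a $P_q$-Anosov representation has virtual cohomological dimension $\vcd(\Gamma)\leq p$ by \cite{GW}. Li \cite{Li} proved that the inequality is strict if the representation is also $P_1$-Anosov. We remove this extra assumption when $p=q+1$, and we relax it in the other signatures. Set
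\[
\mathcal E=\{(8,5),\ (8,6),\ (16,7),\ (16,8),\ (16,9)\}.
\]

\begin{maintheo}
Let $p>q\geq 2$, let $\Gamma$ be a word hyperbolic group, and let $\rho:\Gamma\to\PO(p,q)$ be $P_q$-Anosov. Then $\vcd(\Gamma)<p$ in each of the following cases.
\begin{itemize}
\item[\textup{(A)}] $p=q+1$.
\item[\textup{(B)}] $\rho$ is also $P_k$-Anosov for some $1\leq k<q$, and either $k\in\{1,q-1\}$ or $(p,q)\notin\mathcal E$.
\end{itemize}
\end{maintheo}

Li's theorem is the case $k=1$ of (B); our proof does not use it. Some assumption beyond the $P_q$-Anosov property is needed in general, since uniform lattices of $\mathrm U(n,1)<\SO(2n,2)$ and $\mathrm{Sp}(n,1)<\SO(4n,4)$ satisfy $\vcd=p$. The set $\mathcal E$ comes from a dimension count in our proof, and we do not know whether it can be dropped.

\paragraph{Compact Clifford--Klein forms.}
The pseudo-Riemannian hyperbolic space $\HH^{p,q-1}$ is the space of negative lines in $\R^{p,q}$. A \emph{compact quotient} of it is given by a discrete subgroup of $\PO(p,q)$ acting properly discontinuously and cocompactly. Kobayashi's space form conjecture \cite{Ko} predicts that, in indefinite signature, compact quotients exist only for $\HH^{2n,1}$, $\HH^{4n,3}$ and $\HH^{8,7}$, where examples are known (see \cite{Ku,KY}).

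The strongest general obstruction is due to Kassel, Morita and Tholozan \cite[Th.~1.7]{KMT}: the integer $q$ must be at most the Radon--Hurwitz number of $p$. The first spaces left open by their theorem are $\HH^{4,2}$, $\HH^{8,2}$, $\HH^{8,4}$, $\HH^{8,5}$ and $\HH^{8,6}$, and they single out $\HH^{4,2}$ in \cite[Question~1.15]{KMT}. By Kassel--Tholozan \cite{KT}, compact quotients correspond to $P_q$-Anosov subgroups with $\vcd=p$. Part (A) therefore answers this question.

\begin{coro}\label{cor:spaceform}
The spaces $\HH^{4,2}$ and $\HH^{8,6}$ admit no compact quotients.
\end{coro}

Li \cite{Li} had excluded those compact quotients of $\HH^{4,2}\simeq \mathrm G_2'/\SU(2,1)$ which come from subgroups of the split exceptional group $\mathrm G_2'$.

A competing conjecture \cite[Conj.~1.14]{KMT}, which goes back to an unpublished draft of Kobayashi and Yoshino, states that a reductive homogeneous space has compact quotients if and only if it has local geometric fibrations. By \cite[Prop.~1.13]{KMT}, the latter condition means that the associated tangential homogeneous space has compact quotients. This condition holds for $\HH^{4,2}$ and $\HH^{8,6}$ by \cite[Th.~1.1.6]{KY}, as explained just before \cite[Question~1.15]{KMT}. Hence:

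\begin{coro}\label{cor:conj}
Conjecture~1.14 of \cite{KMT} is false. There are reductive symmetric spaces without compact quotients whose tangential spaces have compact quotients.
\end{coro}

\paragraph{Growth of Anosov subgroups of $\SO_0(q+1,q)$.}
Part (A) is new for $q=3$ and $q=7$. For other $q$ it follows from \cite{KT,KMT}, and for $q\equiv1,2 \pmod 4$ Kineider--Troubat \cite{KiTr} show that only virtually free and virtually surface groups occur. The two new cases cannot be decided by transversality of the limit set alone: Evans and Riestenberg \cite{ER} construct transverse spheres of dimensions $3$ and $7$ in the full flag manifolds of $\SO_0(4,3)$ and $\SO_0(8,7)$. We use instead the following estimate, which holds in every cohomological dimension. Here $\sigma_1\geq\sigma_2\geq\cdots$ are the singular values and $|\gamma|$ is the word length.

\begin{theo}\label{th:growth}
Let $q$ be odd and let $\Gamma<\SO_0(q+1,q)$ be a $P_q$-Anosov subgroup. Then
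\[
\sup_{n\geq 0}\ \sum_{|\gamma|=n}\frac1{\sigma_1(\gamma)\cdots\sigma_q(\gamma)}<\infty .
\]
\end{theo}

The parity of $q$ enters through the sign behind Margulis's invariant for affine actions \cite{Ma1,AMS}. The same sign makes the ``positive wings'' of transverse isotropic planes disjoint in Smilga's work \cite{Sm}. Bounding orbit growth by adding up volumes of shadows goes back to Sullivan \cite{Su}. The closest result we know is that of Pozzetti--Sambarino--Wienhard \cite{PSW} on Lipschitz limit sets, and we were led to Theorem~\ref{th:growth} by reading it in the spin representation of $\mathrm{Spin}(4,3)$. Our proof needs neither irreducibility nor regularity of the limit set.

\paragraph{Incompatibility with the other Anosov conditions.}
Li deduced from the case $k=1$ that the group of a compact quotient is never $\HH^{p,q-1}$-convex cocompact. Part (B) extends the underlying incompatibility to all the other simple roots.

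\begin{coro}\label{cor:roots}
Let $p>q\geq 2$ with $(p,q)\notin\mathcal E$, and let $\Gamma<\PO(p,q)$ define a compact quotient of $\HH^{p,q-1}$. Then $\Gamma$ is $P_k$-Anosov if and only if $k=q$.
\end{coro}

\paragraph{Outline of the proof of the Main Theorem.}
Assume $\vcd(\Gamma)=p$, so that $\Gamma$ acts cocompactly on $\HH^{p,q-1}$. Integrating a power of the Euclidean norm over the translates of a compact set shows that the series $\sum_\gamma(\sigma_1\cdots\sigma_q)^{-1}\sigma_q^{2-p}$ diverges. (Integrability arguments were used against compact quotients, in a different way, by Margulis \cite{Ma2}.) Since $\sigma_q(\gamma)$ grows exponentially with $|\gamma|$, this contradicts Theorem~\ref{th:growth} when $p=q+1$.

For (B), we first note that the limit $q$-planes fill the isotropic cone. An open and closed argument then shows that every negative vector is orthogonal to some limit $k$-plane. We use this to contract a sphere which links the union of the limit $k$-planes, inside the complement of that union in the cone. This is impossible. The case $k=q-1$ is finished by an orientation argument instead.

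\paragraph{Organization of the paper.}
Section~\ref{s:pre} fixes notation, states the results we quote, and draws two consequences of cocompactness. Section~\ref{s:obs} contains the proof of Theorem~\ref{th:growth}, then the study of a second Anosov condition, and finally the proofs of the Main Theorem and its corollaries.

\section{Preliminaries and preparatory results}\label{s:pre}

\subsection{The group $\SO_0(p,q)$}

Let $p>q\geq1$. Write $\R^{p,q}=V\oplus W$, where $V$ and $W$ are oriented Euclidean spaces with positive orthonormal bases $(v_1,\dots,v_p)$ and $(w_1,\dots,w_q)$. We denote by $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ the Euclidean product and norm of the orthogonal sum, and by $\Sph(L)$ the unit sphere of a subspace $L$. The form of signature $(p,q)$ is
\[
\ob(u,u')=\langle Ju,u'\rangle,\qquad J=\mathrm{id}_V\oplus(-\mathrm{id}_W).
\]
We put $Q(u)=\ob(u,u)$. The symbol $\perp$ always refers to $\ob$. Every isotropic $q$-plane is the graph $\{Aw+w:w\in W\}$ of a unique linear isometric embedding $A:W\to V$.

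Let $K=\SO(V)\times\SO(W)$, let $e_i^\pm=(v_i\pm w_i)/\sqrt2$ for $i\leq q$, and let $E^\pm=\Span(e_1^\pm,\dots,e_q^\pm)$. Each $g\in\SO_0(p,q)$ has a Cartan decomposition $g=\kappa a\kappa'$ with $\kappa,\kappa'\in K$ and
\[
ae_i^\pm=\sigma_i(g)^{\pm1}e_i^\pm\quad(i\leq q),\qquad av_j=v_j\quad(j>q),\qquad \sigma_1(g)\geq\dots\geq\sigma_q(g)\geq1 .
\]
We abbreviate
\[
\Pi(g)=\sigma_1(g)\cdots\sigma_q(g).
\]
If $\sigma_q(g)>1$, the isotropic $q$-plane $U(g)=\kappa E^+$ depends only on $g$, since it is the sum of the eigenspaces of $gg^T$ with eigenvalue greater than $1$. The same description gives $U(g^{-1})=\kappa'^{-1}E^-$. As $a$ does not expand the Euclidean orthogonal complement of $E^+$,
\begin{equation}\label{eq:dist}
\dist\big(gu,U(g)\big)\leq\|u\|\qquad\text{for all }u\in\R^{p,q}.
\end{equation}

\subsection{Anosov representations}

Let $\Gamma$ be a word hyperbolic group with a fixed finite symmetric generating set. We write $\bd$ for its Gromov boundary and $(\gamma\,|\,\eta)=\frac12(|\gamma|+|\eta|-|\gamma^{-1}\eta|)$ for the Gromov product. We use the following standard properties of Anosov subgroups.

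\begin{theo}[{see \cite[Th.~1.3 and \S5]{GGKW}, \cite{KLP}, \cite[\S4]{BPS}}]\label{th:anosov}
Let $\Gamma<\SO_0(p,q)$ be $P_q$-Anosov.
\begin{itemize}
\item[\textup{(1)}] There are $c,C>0$ such that $\sigma_q(\gamma)\geq e^{c|\gamma|-C}$ for all $\gamma\in\Gamma$.
\item[\textup{(2)}] There is a continuous equivariant map $x\mapsto E_x$ from $\bd$ to the space of isotropic $q$-planes, with $E_x\cap E_y^\perp=\{0\}$ for $x\neq y$.
\item[\textup{(3)}] If $\gamma_n\in\Gamma$ converges to $x\in\bd$, then $U(\gamma_n)\to E_x$.
\item[\textup{(4)}] If $\Gamma$ is also $P_k$-Anosov, there is a continuous equivariant map $x\mapsto F_x$ to the space of isotropic $k$-planes, with $F_x\subset E_x$ and $F_x\cap F_y^\perp=\{0\}$ for $x\neq y$.
\end{itemize}
\end{theo}

We denote by $A_x:W\to V$ the isometric embedding whose graph is $E_x$.

By Bestvina--Mess \cite{BM}, $\vcd(\Gamma)=\dim\bd+1$ whenever $\Gamma$ is virtually torsion-free. We take this formula as the definition of $\vcd$ for an arbitrary word hyperbolic group.

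\begin{theo}\label{th:KT}
Let $p>q\geq2$.
\begin{itemize}
\item[\textup{(1)}] \textup{\cite[Prop.~8.3]{GW}} If $\rho:\Gamma\to\PO(p,q)$ is $P_q$-Anosov, then $\vcd(\Gamma)\leq p$.
\item[\textup{(2)}] \textup{\cite[Th.~1.10]{KT}} A discrete subgroup of $\PO(p,q)$ acts properly discontinuously and cocompactly on $\HH^{p,q-1}$ if and only if it is word hyperbolic, $P_q$-Anosov, and of virtual cohomological dimension $p$.
\end{itemize}
\end{theo}

\subsection{Compact quotients of $\HH^{p,q-1}$}\label{ss:compact}

\begin{defn}
Let $p>q\geq2$. A subgroup $\Gamma<\SO_0(p,q)$ is \emph{extremal} if it is torsion-free, $P_q$-Anosov, and $\vcd(\Gamma)=p$.
\end{defn}

By Theorem~\ref{th:KT}(2), an extremal group acts properly discontinuously and cocompactly on the quadric $\{Q=-1\}$, which is a double cover of $\HH^{p,q-1}$. We record one topological and one quantitative consequence.

\subsubsection{The limit planes fill the isotropic cone}

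Let $\mathcal N$ be the set of nonzero isotropic vectors. The Radon--Hurwitz number of $p=2^{4i+j}m$, with $m$ odd and $0\leq j\leq 3$, is $\RH(p)=8i+2^j$. The next lemma is essentially known: compare \cite[\S8]{GW} for the first part, while the inequality in the second part is \cite[Th.~1.7]{KMT}. We include a short proof.

\begin{lem}\label{lem:fill}
Let $\Gamma<\SO_0(p,q)$ be extremal.
\begin{itemize}
\item[\textup{(1)}] The map $(x,e)\mapsto e$ is a homeomorphism from $\{(x,e):x\in\bd,\ e\in E_x\setminus\{0\}\}$ onto $\mathcal N$.
\item[\textup{(2)}] The boundary $\bd$ is homeomorphic to $\Sph^{p-1}$, and $q\leq\RH(p)$.
\end{itemize}
\end{lem}

\begin{proof}
(1) Up to scaling, an element of $\mathcal N$ is $e=v+w$ with $v\in\Sph(V)$ and $w\in\Sph(W)$. The vectors $u_n=\sinh(n)v+\cosh(n)w$ satisfy $Q(u_n)=-1$, so $u_n=\gamma_nu_n'$ with $\gamma_n\in\Gamma$ and $(u_n')$ bounded. Since $\|u_n\|\to\infty$, a subsequence of $(\gamma_n)$ converges to some $x\in\bd$. By \eqref{eq:dist}, the distance from $u_n/\cosh(n)$ to $U(\gamma_n)$ tends to $0$. Hence $e\in E_x$ by Theorem~\ref{th:anosov}(3), and the map is onto. It is injective by transversality. On unit vectors it is a continuous bijection between compact Hausdorff spaces, so it is a homeomorphism.

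(2) By (1), $x\mapsto A_xw_1$ is a continuous bijection $\bd\to\Sph(V)$, hence a homeomorphism. The vectors $A_xw_2,\dots,A_xw_q$ are orthonormal and tangent to $\Sph(V)$ at $A_xw_1$. By Adams \cite{Ad}, $\Sph^{p-1}$ carries at most $\RH(p)-1$ pointwise independent continuous vector fields.
\end{proof}

\subsubsection{A divergent series}

\begin{prop}\label{prop:diverge}
If $\Gamma<\SO_0(p,q)$ is extremal, then
\[
\sum_{\gamma\in\Gamma}\frac1{\Pi(\gamma)\,\sigma_q(\gamma)^{p-2}}=\infty .
\]
\end{prop}

\begin{proof}
Let $d=p+q$ and $Y=\{-2\leq Q\leq-1\}$. All integrals are taken with respect to Lebesgue measure, which $\SO_0(p,q)$ preserves.

Fix $v\in V$ with $\|v\|\geq1$. The vectors $w\in W$ with $v+w\in Y$ form the shell $\|v\|^2+1\leq\|w\|^2\leq\|v\|^2+2$. Its volume is at least a constant times $\|v\|^{q-2}$, and on it $\|v+w\|\leq2\|v\|$. Thus, for some $c_1>0$,
\begin{equation}\label{eq:infinite}
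\int_Y\|u\|^{2-d}\,du\ \geq\ c_1\int_{v\in V,\ \|v\|\geq1}\|v\|^{-p}\,dv=\infty .
\end{equation}

By cocompactness there is $R>1$ such that the $\Gamma$-translates of $Y_R=\{u\in Y:\|u\|\leq R\}$ cover $Y$. Let $\gamma=\kappa a\kappa'\in\Gamma$. As $Y_R$ and the norm are $K$-invariant,
\[
\int_{\gamma Y_R}\|u\|^{2-d}\,du=\int_{Y_R}\|au\|^{2-d}\,du .
\]
Write $u\in Y_R$ as $u=\sum s_ie_i^++\sum t_ie_i^-+z$, with $s,t\in\R^q$ and $z\in\Span(v_{q+1},\dots,v_p)$. From $2\langle s,t\rangle+\|z\|^2=Q(u)\leq-1$ and $\|t\|\leq R$ we get $\|s\|\geq1/(2R)$. With $D=\operatorname{diag}(\sigma_1(\gamma),\dots,\sigma_q(\gamma))$, this gives $\|au\|\geq\|Ds\|\geq\sigma_q(\gamma)/(2R)$. Since $d-2=(p-2)+q$,
\[
\|au\|^{2-d}\leq(2R)^{p-2}\,\sigma_q(\gamma)^{2-p}\,\|Ds\|^{-q}.
\]
In polar coordinates,
\[
\int_{\frac1{2R}\leq\|s\|\leq R}\|Ds\|^{-q}\,ds=\log(2R^2)\int_{\Sph^{q-1}}\|D\theta\|^{-q}\,d\theta=q\log(2R^2)\,\vol\{s:\|Ds\|\leq1\},
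\]
and the last volume is $\Pi(\gamma)^{-1}$ times that of the unit ball. The variables $t$ and $z$ range over a bounded set. So there is $c_2$, independent of $\gamma$, with
\[
\int_{\gamma Y_R}\|u\|^{2-d}\,du\leq\frac{c_2}{\Pi(\gamma)\,\sigma_q(\gamma)^{p-2}} .
\]
Summing over $\Gamma$ and comparing with \eqref{eq:infinite} proves the proposition.
\end{proof}

\section{Obstructions for Anosov representations}\label{s:obs}

\subsection{The growth estimate for $\SO_0(q+1,q)$}

In this subsection $q$ is odd and $p=q+1$. To each element $g$ with $\sigma_q(g)>1$ we attach a subset of $\Sph(V)$ of volume at least a constant times $\Pi(g)^{-1}$. We then show that the subsets attached to elements of $\Gamma$ of a given length have bounded overlap.

Let $E$ be an isotropic $q$-plane, the graph of $A:W\to V$. Define $\nu(E)\in\Sph(V)$ by requiring that $(Aw_1,\dots,Aw_q,\nu(E))$ be a positive orthonormal basis of $V$. The map $\nu$ is continuous. It is $K$-equivariant, because $(\kappa_1,\kappa_2)\in K$ sends the graph of $A$ to the graph of $\kappa_1A\kappa_2^{-1}$, and $\kappa_1,\kappa_2$ preserve the orientations. The plane $E^\pm$ is the graph of $w_i\mapsto\pm v_i$, so
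\[
\nu(E^+)=v_p,\qquad\nu(E^-)=(-1)^qv_p=-v_p .
\]
For $g=\kappa a\kappa'$ with $\sigma_q(g)>1$, put $\nu(g)=\nu(U(g))$. Then
\begin{equation}\label{eq:nu}
\nu(g)=\kappa v_p,\qquad\nu(g^{-1})=-\kappa'^{-1}v_p .
\end{equation}
Define
\[
B(g)=\Big\{u\in\Sph(V):\ \|g^{-1}u+\nu(g^{-1})\|\leq\tfrac14\Big\}.
\]

\begin{lem}\label{lem:box}
Let $g\in\SO_0(q+1,q)$ with $\sigma_q(g)>1$.
\begin{itemize}
\item[\textup{(1)}] For all $u\in\R^{q+1,q}$, we have $\langle gu,\nu(g)\rangle+\langle u,\nu(g^{-1})\rangle=0$.
\item[\textup{(2)}] The spherical volume of $B(g)$ is at least $(4q)^{-q}\,\Pi(g)^{-1}$.
\end{itemize}
\end{lem}

\begin{proof}
(1) The matrix $a$ is symmetric and fixes $v_p$. By \eqref{eq:nu},
\[
\langle gu,\nu(g)\rangle=\langle a\kappa'u,v_p\rangle=\langle\kappa'u,v_p\rangle=-\langle u,\nu(g^{-1})\rangle .
\]

(2) Let $\varepsilon=1/(8q)$. For $s\in\R^q$ with $|s_i|\leq\varepsilon/\sigma_i(g)$ for all $i$, consider
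\[
u=\kappa\Big(\sum_{i=1}^qs_iv_i+\sqrt{1-\|s\|^2}\;v_p\Big)\in\Sph(V).
\]
Since $\|a^{-1}v_i\|\leq\sigma_i(g)$ for $i\leq q$, formula \eqref{eq:nu} gives
\[
\|g^{-1}u+\nu(g^{-1})\|=\|a^{-1}\kappa^{-1}u-v_p\|\leq\sum_{i=1}^q|s_i|\sigma_i(g)+\|s\|^2\leq q\varepsilon+q\varepsilon^2\leq\tfrac14 .
\]
So $B(g)$ contains a graph over a box of volume $(2\varepsilon)^q\,\Pi(g)^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:growth}]
There is $L>0$ such that $\sigma_q(\gamma)>1$ whenever $|\gamma|\geq L$, and such that for $\gamma,\eta\in\Gamma$,
\begin{equation}\label{eq:close}
(\gamma\,|\,\eta)\geq L\quad\Longrightarrow\quad\|\nu(\gamma)-\nu(\eta)\|\leq\tfrac14 .
\end{equation}
The first requirement follows from Theorem~\ref{th:anosov}(1). For the second, two sequences whose Gromov products tend to infinity converge, after extraction, to the same point $x\in\bd$. By Theorem~\ref{th:anosov}(3), their images under $\nu$ both converge to $\nu(E_x)$.

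Let $|\gamma|=|\eta|=n\geq L$, suppose that $u\in B(\gamma)\cap B(\eta)$, and put $h=\eta^{-1}\gamma$. We claim that $|h|<2L$. Since $\gamma h^{-1}=\eta$ and $\eta h=\gamma$,
\[
(\gamma^{-1}\,|\,h^{-1})=(\eta^{-1}\,|\,h)=|h|/2 .
\]
Assume $|h|\geq2L$, and let $u'=\gamma^{-1}u$, so that $hu'=\eta^{-1}u$. By \eqref{eq:close} and the definitions of $B(\gamma)$ and $B(\eta)$,
\[
\|u'+\nu(h^{-1})\|\leq\tfrac12,\qquad\|hu'+\nu(h)\|\leq\tfrac12 .
\]
Hence $\langle u',\nu(h^{-1})\rangle\leq-\frac12$ and $\langle hu',\nu(h)\rangle\leq-\frac12$. These two numbers have sum zero by Lemma~\ref{lem:box}(1). This contradiction proves the claim.

Let $M$ be the number of elements of $\Gamma$ of length less than $2L$. By the claim, a point of $\Sph(V)$ lies in at most $M$ of the sets $B(\gamma)$ with $|\gamma|=n$. Lemma~\ref{lem:box}(2) now gives
\[
\sum_{|\gamma|=n}\Pi(\gamma)^{-1}\leq(4q)^q\,M\,\vol(\Sph(V))\qquad\text{for all }n\geq L.\qedhere
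\]
\end{proof}

\subsection{Extremal groups with a second Anosov condition}

\begin{prop}\label{prop:second}
Let $\Gamma<\SO_0(p,q)$ be extremal and $P_k$-Anosov, with $1\leq k<q$. Then $p\leq k(q-k+1)$ and $k\neq q-1$.
\end{prop}

Throughout this subsection $\Gamma$ is as in the proposition, and $r=q-k$. Put
\[
\Sigma=\bigcup_{x\in\bd}F_x,\qquad\Xi=\bigcup_{x\in\bd}F_x^\perp,\qquad\Omega=\mathcal N\setminus\Sigma .
\]
These sets are invariant under $\Gamma$ and under nonzero scalars. The sets $\Sigma$ and $\Xi$ are closed in $\R^{p,q}$ because $\bd$ is compact. By Lemma~\ref{lem:fill}, $\Omega$ is the complement of the subbundle $(F_x)$ in the vector bundle $(E_x)$. We thus have a locally trivial fibration
\[
\pi:\Omega\to\bd\simeq\Sph^{p-1},\qquad\pi^{-1}(x)=E_x\setminus F_x .
\]
We also use the subspaces
\[
N_x=V\cap F_x^\perp,\qquad R_x=W\cap F_x^\perp,
\]
and the projection $W_x$ of $F_x$ to $W$. Thus $F_x=\{A_xw+w:w\in W_x\}$. The space $R_x$ is the orthogonal complement of $W_x$ in $W$ and has dimension $r$. The space $N_x$ has codimension $k$ in $V$.

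\begin{lem}\label{lem:interior}
The set $\Omega$ is contained in the interior of $\Xi$ in $\R^{p,q}$.
\end{lem}

\begin{proof}
For $e\in\Omega$, let $n(e)$ be the Euclidean orthogonal projection of $Je$ to $F_{\pi(e)}^\perp$. It depends continuously on $e$, and $\ob(e,n(e))=\|n(e)\|^2$. It is nonzero, for otherwise $e$ would lie in $(F_{\pi(e)}^\perp)^\perp=F_{\pi(e)}$. Set $\Phi(e,t)=e+t\,n(e)$. As $E_x\subset F_x^\perp$, the map $\Phi$ takes values in $\Xi$. Moreover
\[
Q(\Phi(e,t))=2t\|n(e)\|^2+t^2Q(n(e))
\]
has the sign of $t$ for $0<|t|\leq1$.

Fix $f\in\Omega$ and let $d=p+q$. Since $Q$ is a submersion at $f$, there is a chart $(\psi,Q):O\to\R^{d-1}\times\R$ of $\R^{p,q}$ sending $f$ to $0$. For small $\delta>0$ and $s\in[-\delta,\delta]^{d-1}$, the point $e(s)$ with coordinates $(s,0)$ lies in $\Omega$. Choose $0<\varepsilon\leq1$ so small that, for all such $s$ and all $|t|\leq\varepsilon$, we have $\Phi(e(s),t)\in O$ and $\|\psi(\Phi(e(s),t))-s\|\leq\delta/2$. Consider the continuous map
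\[
[-\delta,\delta]^{d-1}\times[-\varepsilon,\varepsilon]\to\R^d,\qquad(s,t)\mapsto(\psi,Q)\big(\Phi(e(s),t)\big).
\]
For each $i$, its $i$-th component is negative on the lower $i$-th face of the box and positive on the upper one. This remains true after subtracting a small constant vector. By the Poincar\'e--Miranda theorem, the image contains a neighborhood of $0$. So $\Xi$ contains a neighborhood of $f$.
\end{proof}

\begin{lem}\label{lem:all}
Every vector $u$ with $Q(u)<0$ belongs to $\Xi$.
\end{lem}

\begin{proof}
The cone $\mathcal H=\{Q<0\}$ is connected because $q\geq2$. The subset $\mathcal H\cap\Xi$ is closed in $\mathcal H$, and it is nonempty because $R_x\neq\{0\}$. We show that it is open.

Let $u\in\mathcal H\cap F_x^\perp$, and let $(\gamma_n)$ be a geodesic ray in $\Gamma$ from the identity to $x$. After extraction,
\[
\gamma_n^{-1}\to z\in\bd,\qquad\gamma_n^{-1}x\to x'\in\bd,\qquad\frac{\gamma_n^{-1}u}{\|\gamma_n^{-1}u\|}\to f .
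\]
We have $z\neq x'$, since $\gamma_n^{-1}$ is joined to $\gamma_n^{-1}x$ by a geodesic ray through the identity. The action of $\Gamma$ on the closed quadric $\{Q=Q(u)\}$ is proper, so $\|\gamma_n^{-1}u\|\to\infty$. Then \eqref{eq:dist} and Theorem~\ref{th:anosov}(3) give $f\in E_z$. On the other hand $\gamma_n^{-1}u\in F_{\gamma_n^{-1}x}^\perp$, so $f\in F_{x'}^\perp$, and transversality gives $f\notin F_z$. Hence $f\in\Omega$.

By Lemma~\ref{lem:interior}, $\gamma_n^{-1}u/\|\gamma_n^{-1}u\|$ is interior to $\Xi$ for large $n$. By invariance of $\Xi$, so is $u$.
\end{proof}

Fix $x_0\in\bd$, and choose a closed $r$-dimensional hemisphere $\mathbf D\subset\Sph(W)$ with boundary $\partial\mathbf D=\Sph(R_{x_0})$. This is possible because $r<q$. Define
\[
\iota:\partial\mathbf D\to\Omega,\qquad\iota(w)=A_{x_0}w+w .
\]

\begin{lem}\label{lem:link}
The map $\iota$ has no continuous extension $\mathbf D\to\Omega$.
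\end{lem}

\begin{proof}
The map $\iota$ parametrizes a sphere centered at $0$ in a complement of $F_{x_0}$ in $E_{x_0}$. It is therefore a homotopy equivalence from $\partial\mathbf D$ to the fiber $\pi^{-1}(x_0)$. Suppose that $\bar\iota:\mathbf D\to\Omega$ extends it. Since $r\leq q-1<p-1$, the map $\pi\circ\bar\iota:\mathbf D\to\Sph^{p-1}$ is homotopic relative to $\partial\mathbf D$ to the constant map $x_0$. Lifting this homotopy relative to $\partial\mathbf D$ gives an extension of $\iota$ with values in $\pi^{-1}(x_0)$. The identity of the sphere $\partial\mathbf D$ is then null-homotopic, which is false.
\end{proof}

\begin{lem}\label{lem:extend}
If $p>k(r+1)$, then $\iota$ has a continuous extension $\mathbf D\to\Omega$.
\end{lem}

\begin{proof}
Consider the compact set
\[
\mathcal C=\{v+w:\ x\in\bd,\ v\in\Sph(N_x),\ w\in\Sph(R_x)\}.
\]
It is disjoint from $\Sigma$. Indeed, such a vector $v+w$ is a nonzero element of $F_x^\perp$, so it lies in no $F_y$ with $y\neq x$. It does not lie in $F_x$ either, because $w\in F_x^\perp$ and $\ob(v+w,w)=-1$. Let $\varepsilon=\dist(\mathcal C,\Sigma)>0$.

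Triangulate $\mathbf D$ by simplices of diameter less than $\varepsilon$, with $\partial\mathbf D$ as a subcomplex. By Lemma~\ref{lem:all}, for each vertex $\alpha$ we can choose $x(\alpha)\in\bd$ with $\alpha\in R_{x(\alpha)}$. We take $x(\alpha)=x_0$ if $\alpha\in\partial\mathbf D$. For a simplex $\tau$, let $N_\tau$ be the intersection of the spaces $N_{x(\alpha)}$ over the vertices $\alpha$ of $\tau$. Then
\[
\dim N_\tau\geq p-k(\dim\tau+1),\qquad\tau\subset\tau'\ \Longrightarrow\ N_{\tau'}\subset N_\tau .
\]

The $j$-simplices of the barycentric subdivision correspond to the chains $\tau_0\subsetneq\dots\subsetneq\tau_j$. We construct a continuous map $\varphi:\mathbf D\to\Sph(V)$ which sends the simplex of each such chain into $\Sph(N_{\tau_0})$. On $\partial\mathbf D$ we set $\varphi(w)=A_{x_0}w$. This is allowed, since $N_\tau=N_{x_0}$ for $\tau\subset\partial\mathbf D$, and $A_{x_0}w=\iota(w)-w\in F_{x_0}^\perp$.

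On the other simplices we proceed by induction on $j$. The faces of the simplex $\tau_0\subsetneq\dots\subsetneq\tau_j$ are subchains, whose smallest elements contain $\tau_0$. So its boundary is already mapped into $\Sph(N_{\tau_0})$. As $\dim\tau_0\leq r-j$,
\[
\dim N_{\tau_0}\geq p-k(r+1)+kj\geq j+1 .
\]
Thus $\Sph(N_{\tau_0})$ is a nonempty sphere of dimension at least $j$, and $\varphi$ extends over the $j$-simplex with values in it.

Now let $w\in\mathbf D$ lie in the simplex $\tau_0\subsetneq\dots\subsetneq\tau_j$, and let $\alpha$ be a vertex of $\tau_0$. Then $\varphi(w)+\alpha\in\mathcal C$. Also $\|w-\alpha\|<\varepsilon$, because both points lie in $\tau_j$. Hence the isotropic vector $\varphi(w)+w$ is not in $\Sigma$, and $w\mapsto\varphi(w)+w$ is the required extension.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:second}]
Lemmas~\ref{lem:link} and~\ref{lem:extend} give $p\leq k(r+1)=k(q-k+1)$.

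Suppose that $k=q-1$. Then $(R_x)$ is a line bundle over $\bd\simeq\Sph^{p-1}$, which is simply connected since $p\geq3$. Let $\ell:\bd\to\Sph(W)$ be a continuous unit section. By Lemma~\ref{lem:all}, the closed sets $\ell(\bd)$ and $-\ell(\bd)$ cover the connected sphere $\Sph(W)$, so they meet. Moreover $\ell$ is not injective, by invariance of domain, since $p>q$. We obtain $x_1\neq y_1$ and $x_2\neq y_2$ with
\[
\ell(x_1)=-\ell(y_1),\qquad\ell(x_2)=\ell(y_2).
\]

Orient the hyperplane $W_x\subset W$ by its normal $\ell(x)$. For $x\neq y$, the pairing
\[
W_x\times W_y\to\R,\qquad(w,w')\mapsto-\ob(A_xw+w,A_yw'+w')=\langle w,w'\rangle-\langle A_xw,A_yw'\rangle
\]
is nondegenerate, by transversality of $F_x$ and $F_y$. Let $\Delta(x,y)\neq0$ be its determinant in positive orthonormal bases. The function $\Delta$ is continuous on the space of ordered pairs of distinct points of $\Sph^{p-1}$. This space is connected, so $\Delta$ has constant sign.

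If $W_x=W_y$ and we use the same orthonormal basis on both sides, the pairing has matrix $I-T$, where $T$ has operator norm at most $1$. Its determinant is nonnegative, because $I-sT$ is invertible for $0\leq s<1$. The orientations of $W_{x_2}=W_{y_2}$ agree, while those of $W_{x_1}=W_{y_1}$ are opposite. Hence $\Delta(x_2,y_2)>0>\Delta(x_1,y_1)$, a contradiction.
\end{proof}

\subsection{Proof of the Main Theorem and its corollaries}

\begin{proof}[Proof of the Main Theorem]
By Theorem~\ref{th:KT}(1), we only have to exclude $\vcd(\Gamma)=p$. Assume this equality. An Anosov representation has finite kernel and discrete image. By Selberg's lemma, the preimage of $\rho(\Gamma)$ in $\OO(p,q)$ has a torsion-free subgroup of finite index contained in $\SO_0(p,q)$. This subgroup has the same Gromov boundary as $\Gamma$ and the same Anosov properties as $\rho$. We may therefore assume that $\Gamma$ is an extremal subgroup of $\SO_0(p,q)$. By Lemma~\ref{lem:fill}, $2\leq q\leq\RH(p)$. In particular $p$ is even, and $p\geq4$.

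\smallskip
(A) If $p=q+1$, then $q$ is odd. Let $S$ be the supremum in Theorem~\ref{th:growth}. By Theorem~\ref{th:anosov}(1),
\[
\sum_{\gamma\in\Gamma}\frac1{\Pi(\gamma)\,\sigma_q(\gamma)^{p-2}}\leq S\sum_{n\geq0}e^{-(p-2)(cn-C)}<\infty .
\]
This contradicts Proposition~\ref{prop:diverge}.

\smallskip
(B) By (A) we may assume $p\geq q+2$. Proposition~\ref{prop:second} gives $k\neq q-1$ and
\[
p\leq k(q-k+1)\leq(q+1)^2/4 .
\]
The first inequality also excludes $k=1$, since $p>q$. So $2\leq k\leq q-2$ and $q\geq4$. It remains to show that $(p,q)\in\mathcal E$.

If $q\geq11$, then $q\leq\RH(p)$ forces $p\geq64$. As $\RH(p)\leq2\log_2p+2$, we get $(q+1)^2/4\leq(\log_2p+\frac32)^2<p$, which is impossible. For $4\leq q\leq10$, the conditions $q\leq\RH(p)$ and $q+2\leq p\leq(q+1)^2/4$ read as follows.
\[
\begin{array}{l|ccccccc}
q&4&5&6&7&8&9&10\\ \hline
p\text{ is a multiple of}&4&8&8&8&8&16&32\\
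p\text{ is at least}&6&7&8&9&10&11&12\\
p\text{ is at most}&6&9&12&16&20&25&30\\ \hline
\text{possible }p&\text{none}&8&8&16&16&16&\text{none}
\end{array}
\]
Thus $k\notin\{1,q-1\}$ and $(p,q)\in\mathcal E$, contrary to the assumption in (B).
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:spaceform}, \ref{cor:conj} and~\ref{cor:roots}]
By Theorem~\ref{th:KT}(2), a group defining a compact quotient of $\HH^{p,q-1}$ is $P_q$-Anosov and has $\vcd=p$. Part (A) excludes this for $(p,q)=(4,3)$ and $(8,7)$, which is Corollary~\ref{cor:spaceform}. The tangential spaces of $\HH^{4,2}$ and $\HH^{8,6}$ have compact quotients by \cite[Th.~1.1.6]{KY}, whose criterion is $q\leq\RH(p)$ in our notation. Together with \cite[Prop.~1.13]{KMT}, this gives Corollary~\ref{cor:conj}. Finally, when $(p,q)\notin\mathcal E$, part (B) shows that such a group is not $P_k$-Anosov for any $k<q$, which is Corollary~\ref{cor:roots}.
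\end{proof}

{\small
\begin{thebibliography}{GGKW}

\bibitem[AMS]{AMS} H.~Abels, G.~A.~Margulis, G.~A.~Soifer, On the Zariski closure of the linear part of a properly discontinuous group of affine transformations, \emph{J. Differential Geom.} 60 (2002).

\bibitem[Ad]{Ad} J.~F.~Adams, Vector fields on spheres, \emph{Ann. of Math.} 75 (1962).

\bibitem[BM]{BM} M.~Bestvina, G.~Mess, The boundary of negatively curved groups, \emph{J. Amer. Math. Soc.} 4 (1991).

\bibitem[BPS]{BPS} J.~Bochi, R.~Potrie, A.~Sambarino, Anosov representations and dominated splittings, \emph{J. Eur. Math. Soc.} 21 (2019).

\bibitem[CT]{CT} R.~Canary, K.~Tsouvalas, Topological restrictions on Anosov representations, \emph{J. Topol.} 13 (2020).

\bibitem[ER]{ER} P.~Evans, J.~M.~Riestenberg, Transverse spheres in flag manifolds, arXiv:2507.19306.

\bibitem[GGKW]{GGKW} F.~Gu\'eritaud, O.~Guichard, F.~Kassel, A.~Wienhard, Anosov representations and proper actions, \emph{Geom. Topol.} 21 (2017).

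\bibitem[GW]{GW} O.~Guichard, A.~Wienhard, Anosov representations: domains of discontinuity and applications, \emph{Invent. Math.} 190 (2012).

\bibitem[KLP]{KLP} M.~Kapovich, B.~Leeb, J.~Porti, Anosov subgroups: dynamical and geometric characterizations, \emph{Eur. J. Math.} 3 (2017).

\bibitem[KMT]{KMT} F.~Kassel, Y.~Morita, N.~Tholozan, Compact quotients of homogeneous spaces and homotopy theory of sphere bundles, arXiv:2601.05857.

\bibitem[KT]{KT} F.~Kassel, N.~Tholozan, Sharpness of proper and cocompact actions on reductive homogeneous spaces, arXiv:2410.08179.

\bibitem[KiTr]{KiTr} C.~Kineider, R.~Troubat, Connected components of the space of triples of transverse partial flags in $\SO_0(p,q)$ and Anosov representations, preprint (2024).

\bibitem[Ko]{Ko} T.~Kobayashi, Discontinuous groups for non-Riemannian homogeneous spaces, in \emph{Mathematics Unlimited: 2001 and Beyond}, Springer, 2001.

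\bibitem[KY]{KY} T.~Kobayashi, T.~Yoshino, Compact Clifford--Klein forms of symmetric spaces -- revisited, \emph{Pure Appl. Math. Q.} 1 (2005).

\bibitem[Ku]{Ku} R.~S.~Kulkarni, Proper actions and pseudo-Riemannian space forms, \emph{Adv. Math.} 40 (1981).

\bibitem[Lab]{Lab} F.~Labourie, Anosov flows, surface groups and curves in projective space, \emph{Invent. Math.} 165 (2006).

\bibitem[Li]{Li} K.~Li, A topological obstruction for Anosov representations into $\PO(p,q)$, arXiv:2610.20197.

\bibitem[Ma1]{Ma1} G.~A.~Margulis, Free completely discontinuous groups of affine transformations, \emph{Dokl. Akad. Nauk SSSR} 272 (1983).

\bibitem[Ma2]{Ma2} G.~A.~Margulis, Existence of compact quotients of homogeneous spaces, measurably proper actions, and decay of matrix coefficients, \emph{Bull. Soc. Math. France} 125 (1997).

\bibitem[PSW]{PSW} M.~B.~Pozzetti, A.~Sambarino, A.~Wienhard, Anosov representations with Lipschitz limit set, \emph{Geom. Topol.} 27 (2023).

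\bibitem[Sm]{Sm} I.~Smilga, Fundamental domains for properly discontinuous affine groups, \emph{Geom. Dedicata} 171 (2014).

\bibitem[Su]{Su} D.~Sullivan, The density at infinity of a discrete group of hyperbolic motions, \emph{Publ. Math. IH\'ES} 50 (1979).

\end{thebibliography}
}

\end{document}
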